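\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Hp}{\mathbb H}
\newcommand{\mc}{\mathcal}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\epsilon}
\newcommand{\ii}{\mathbf i}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Most Fatou components are small for all polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the diameters of the Fatou components of any polynomial tend to zero. Siegel disks and Cremer points are allowed, with arbitrary rotation numbers and arbitrary critical orbits. This confirms a conjecture of J.~Zeng.
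\end{abstract}

\maketitle

\section{Introduction}

Let $f:\C\to\C$ be a polynomial of degree $d\ge2$, with Julia set $J_f$ and filled Julia set $K_f$. Its bounded Fatou components are disjoint, so their areas tend to zero. Zeng \cite{Ze} showed that their diameters also tend to zero if $f$ has no irrationally neutral cycle, and conjectured that this hypothesis can be dropped. We prove the conjecture.

\begin{thm}\label{th:main}
Let $f$ be a polynomial of degree at least two, and let $\eps>0$. Then only finitely many Fatou components of $f$ have diameter greater than $\eps$.
\end{thm}

In particular, the iterated preimages of an arbitrary Siegel disk shrink. We do not need to know that its boundary is a Jordan curve. The other bounded components are Jordan domains by Roesch and Yin \cite{RY}.

Earlier results on the preimages of Siegel disks restrict the rotation number or the critical orbits. For quadratic polynomials, shrinking follows from local connectivity, proved by Petersen \cite{Pe} for bounded type and by Petersen and Zakeri \cite{PZ} for almost every rotation number. For bounded type in higher degree, see \cite{WYZZ,Ya,DY}. The closest work is that of Dudko and Lim \cite{DLi}, who bound the preimages of a fixed quadratic Siegel disk uniformly in the rotation number. There the only critical orbit stays on the rotating set. In higher degree, further critical orbits may accumulate on that set and on all of its preimages, and this is our main difficulty.

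Zeng's proof uses puzzles. We supply a puzzle for an irrationally neutral point. An \emph{end} is the intersection of a nested sequence of closed puzzle pieces, one of each depth.

\begin{thm}\label{th:puzzle}
Let $f$ have connected Julia set and an irrationally neutral fixed point $0$. Then there are full continua $0\in H\subset A^*\subset K_f$ with boundaries in $J_f$, and a repelling cycle in $A^*$, such that $f:H\to H$ is a homeomorphism, $f(A^*)\subset A^*$, and the following holds. In the puzzle cut out by $A^*$ and a cycle of external rays landing on the repelling cycle, every end that meets $A^*$ either is a point of that cycle, or consists of points eventually mapped into $H$.
\end{thm}

We use two recent works as black boxes. One consists of the two theorems of \cite{Ze}. The other is the pseudo-Siegel bounds of Dudko--Lyubich \cite{DLy} and Dudko--Luo--Zhang \cite{DLZ}, which apply when all critical points lie on the Siegel boundary (Theorem \ref{th:DLZ}).

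Several ideas are also borrowed. Buff, Ch\'eritat and Roesch \cite{BCR} used a maximum principle to reduce to such polynomials when estimating conformal radii. External coordinates are due to P\'erez-Marco \cite{PM}. Our real bounds follow Herman and \'Swi\c{a}tek \cite{Sw} and de Faria--de Melo \cite{FM}. The harmonic measure argument in Proposition \ref{prop:limbs} is a variant of Kahn's push-forward of widths \cite{Ka}. Puzzles built from chains of bubbles were used for bounded type by Yang \cite{Ya}. Section \ref{sec:proof} uses first entry arguments in the manner of \cite{Ze,RY}.

\medskip
\emph{Sketch of the proof.} Quasisymmetry of the external map of a Siegel disk is a plurisubharmonic condition on the polynomial. It therefore passes from the polynomials of \cite{DLZ} to all polynomials. In the limit we get an invariant continuum $H$ whose external map is a quasisymmetric circle map with singular points.

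Limbs made of preimages of $H$ are attached along the backward orbits of these points. A length-area argument, with a covering adapted to the limbs, shows that they shrink whatever the other critical orbits do. A chain of limbs then joins $H$ to a repelling cycle, and this gives the puzzle. Pulling back drags its rays towards $H$ at a definite speed, whereas a ray of small potential moves slowly. This proves Theorem \ref{th:puzzle}.

Finally, a limit of large Fatou components lies in an end. By Theorem \ref{th:puzzle} and bounded degree arguments, the components must lie in a renormalization of $f$ with fewer neutral points, and induction applies.

\section{Hedgehogs and external maps}

In this section we construct $H$. To \emph{fill} a bounded set is to add its bounded complementary components. For a full continuum $X$ we use a universal covering $\pi:\Hp\to\C\sm X$ with deck group generated by $z\mapsto z+1$.

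\subsection{A maximum principle}
Let $\vartheta$ be an irrational number with all but finitely many partial quotients equal to $1$, and let $\lambda=e^{2\pi\ii\vartheta}$.

\begin{thm}[\cite{DLy} for $d=2$; {\cite[Theorem A]{DLZ}}]\label{th:DLZ}
Let $P$ be a polynomial of degree $d$ with a fixed Siegel disk $\Delta$ of rotation number $\vartheta$, and with all critical points on $\partial\Delta$. Filling in the parabolic fjords of $\ol\Delta$ gives a closed $K$-quasidisk $\hat\Delta\supset\ol\Delta$, where $K$ depends only on $d$. The map $P$ is injective on $\hat\Delta$, and no critical value is interior to $\hat\Delta$.
\end{thm}

The last property comes from the construction of $\hat\Delta$. The fjords of level $m$ are based well inside the arcs cut out by the critical points of the return map $P^{q_{m+1}}$, while each critical value is the image of an endpoint under this map. See \cite[\S2.1]{DLi} for a short account in degree two.

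For $a\in\C^{d-1}$ define $P_a$ by $P_a(0)=0$ and $P_a'(z)=\lambda\prod_j(1-a_jz)$, and put $c_j=1/a_j$. The Taylor coefficients of the linearizing map $\phi_a(\zeta)=\zeta+\cdots$ are polynomials in $a$. For $a\ne0$, the Siegel disk $\Delta_a$ is a $K(\vartheta,d)$-quasidisk with a critical point on its boundary, by Shishikura and Zhang \cite{Zh}. Its conformal radius satisfies $r(sa)=r(a)/|s|$. It is upper semicontinuous by Hurwitz's theorem, and lower semicontinuous because invariant curves persist \cite{Ri}. Hence $\ol{\Delta_a}$ varies continuously. Let
$$\mc D=\{r\ge1\}\cup\{0\},\qquad \mc Z=\{a: r(a)=1\text{ and }c_j\in\partial\Delta_a\text{ for all }j\}.$$

\begin{lem}\label{lem:max}
A continuous plurisubharmonic function $u$ near the compact set $\mc D$ satisfies $\max_{\mc D}u=\sup_{\mc Z}u$.
\end{lem}
\begin{proof}
Suppose not. After adding small quadratic terms, $u$ is strictly plurisubharmonic and has a unique maximum on $\mc D$, at a point $a_0\notin\mc Z\cup\{0\}$. Let $W=\{a\in\mc D:u(a)>u(a_0)-\delta\}$. Call an index $j$ \emph{active} on a set if $c_j\in\partial\Delta_a$ for some $a$ in it. For small $\delta$, at most $d-2$ indices are active on $W$. So there is an irreducible algebraic cone $X$ of least dimension that meets $W$ and has at most $\dim X-1$ active indices on $X\cap W$. One index is always active, so $\dim X\ge2$.

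Let $a$ maximize $u$ on $X\cap\mc D$. No analytic disk in $X\cap\mc D$ passes through $a$, so $r(a)=1$. Choose $j$ with $c_j\in\partial\Delta_a$. Suppose that $c_j$ is preperiodic at points of $X$ arbitrarily near $a$. Then one such relation cuts out a cone of dimension $\dim X-1$ that meets $W$ and on which $j$ is not active. This contradicts minimality.

So the orbit of $c_j$ moves holomorphically along a small analytic disk $a(t)\in X$ through $a$, which we take not contained in $\C a$. Its closure moves too. It is an invariant Jordan curve through a critical point, and hence equals $\partial\Delta_{a(t)}$. By a theorem of Sullivan, $\log r(a(t))=\re g(t)$ with $g$ holomorphic; see \cite[\S2.1]{BCR} for these two facts. Then $e^{g(t)}a(t)$, with $g(0)=0$, is an analytic disk in $X\cap\mc D$ through $a$, a contradiction.
\end{proof}

Through $\pi$, the map $P_a|_{\partial\Delta_a}$ induces a homeomorphism $F$ of $\R$, the \emph{external map}.

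\begin{prop}\label{prop:qs}
The external map of $P_a$ is quasisymmetric, with a constant depending only on $d$.
\end{prop}
\begin{proof}
Fix polynomials $\xi,\chi$ in $1/\zeta$ without constant term. Let $x_a$ be the polynomial in $1/z$ with $x_a\circ\phi_a=\xi+\sum_{n\ge1}b_n(a)\zeta^n$, and define $y_a$ from $\chi$ in the same way. The $b_n$ are polynomials in $a$. For $a\in\mc D$, the area formula says that the Dirichlet integral of $x_a$ outside $\phi_a(\D)$ is
$$E(x_a)=\pi\Big(\sum n|\xi_n|^2-\sum n|b_n(a)|^2\Big).$$
We claim that, for an integral around $0$,
\begin{equation}\label{eq:star}
\Big|\oint (x_a\circ P_a)\,dy_a\Big|^2\le C(d)\,E(x_a)E(y_a)\qquad(a\in\mc D).
\end{equation}
The integral is a polynomial in $a$. If the two series on the right are truncated, the ratio of the two sides is continuous and plurisubharmonic. By Lemma \ref{lem:max} we may therefore assume $a\in\mc Z$.

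Let $\hat x$ equal $x_a$ outside $\hat\Delta$, and extend it inside by quasiconformal reflection. Let $\Delta'\supset\Delta_a$ be the univalent pullback of the interior of $\hat\Delta$. Take $x_a\circ P_a$ on $\Delta'\sm\Delta_a$ and $\hat x\circ P_a$ outside $\Delta'$. This extends $x_a\circ P_a$ from $\partial\Delta_a$ to the exterior with energy at most $C(d)E(x_a)$. Now Stokes' formula gives \eqref{eq:star}.

Let $r(a)=1$, and view $F$ as a map of the unit circle. The form $\omega(u,v)=\oint u\,dv$ on $H^{1/2}$ is invariant under quasisymmetric maps \cite{NS}. Polynomials in $1/z$ are dense in the Dirichlet space of the exterior of $\Delta_a$. So \eqref{eq:star} gives $|\omega(X\circ F,Y)|\le C\|X\|\|Y\|$ for all Dirichlet functions $X,Y$ holomorphic outside $\D$. This bounds the positive frequency part $(X\circ F)_+$. Invariance of $\omega$ also gives $\|(X\circ F)_-\|^2-\|(X\circ F)_+\|^2=\|X\|^2$. Thus composition with $F$ has bounded norm on $H^{1/2}$, and $F$ distorts moduli of quadrilaterals by a bounded factor.

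Finally, the Green function of $\ol{\Delta_a}$ satisfies $g\circ P_a\le dg$, so $F$ is $d$-Lipschitz. The two facts together give uniform quasisymmetry \cite{BA}.
\end{proof}

\subsection{The hedgehog}
From here to the end of Section \ref{sec:puzzle}, $J_f$ is connected, $f(0)=0$ and $f'(0)=e^{2\pi\ii\theta}$ with $\theta$ irrational. Constants may depend on $f$ and on the parameters fixed in each statement. The letter $\eta$ denotes an increasing homeomorphism of $[0,\infty)$, which may change from line to line.

Take $\vartheta_n\to\theta$ as above, and let $f_n=e^{2\pi\ii(\vartheta_n-\theta)}f$. Along a subsequence the closed Siegel disks of $f_n$ converge. Let $H$ be the filled limit and $\Omega=\C\sm H$. Then $f(H)\subset H$, and $H$ contains $0$ and a critical point. We may assume that the coverings $\pi_n$ converge to $\pi:\Hp\to\Omega$, and that the external maps converge to a quasisymmetric map $F$ of rotation number $\theta$. Put $G=F^{-1}$.

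We identify $\Omega$ with $\Hp/\Z$ and call $\im z$ the \emph{height}. The word \emph{hyperbolic} refers to $\Omega$. Euclidean quantities in the dynamical plane carry the subscript $e$. Fix a strip $S=\{0<\im z<h\}$ without critical values of $f$.

We may also assume that the lifted critical values of $f_n$ converge in $\ol\Hp$. Away from their real limits, the inverse external maps of $f_n$ are univalent on disks of definite size. Hence there is a set $\mc V\subset\R$, finite modulo $\Z$, such that on each component of $\R\sm\mc V$ the map $G$ extends to an inverse branch $S\to\Hp$ of $f$. We write $G_x$ for the branch at $x$, and $G^k_x=G_{G^{k-1}x}\circ\dots\circ G_x$. At $v\in\mc V$ there are a left branch $G_-$ and a right branch $G_+$, and $G_v$ may denote either one.

We discard $v$ if $G_-=G_+$. The set $\mc V$ remains nonempty, since $f$ is not injective near $H$. The points of $\mc C=G(\mc V)$ are called \emph{singular}, and the points $G^k(c)$ with $c\in\mc C$ and $k\ge0$ are called \emph{precritical}. A \emph{cone} at $x\in\R$ is a set $\Lambda(x,\alpha)=\{z\in\Hp:\im z\ge\alpha|z-x|\}$.

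\begin{lem}\label{lem:sing}
Let $v\in\mc V$ and $c=G(v)$.

\textup{(1)} $G$ extends to a quasiconformal map $\wt G$ near $\R$, symmetric about $\R$, with $\wt G(z)=G_{\re z}(z)$ outside the cones $\{|\re z-v|<\im z\}$. The image of such a cone, called the \emph{sector} at $c$, lies in a cone at $c$.

\textup{(2)} There is a critical point $\hat c\in\partial H$ such that $\dist_e(z,\hat c)\asymp\dist_e(z,H)$ as $z\to c$ in any cone. Such $z$ lie at bounded hyperbolic distance from $f^{-1}(H)\sm H$.

\textup{(3)} The map $\wt f$, equal to $\wt G^{-1}$ on the sectors and to $f$ elsewhere, is a quasiconformal homeomorphism near $H$. In particular $f:H\to H$ is a homeomorphism.
\end{lem}
\begin{proof}
Put $s(t)=G(v+t)-c$. By reflection, $G_\pm$ is univalent on a slit disk about $v$, and it omits $c$. Let $z$ lie in a cone at $v$, and let $t=|z-v|$. Koebe's theorem and quasisymmetry give
$$\im G_\pm(z)\asymp|G_\pm(z)-c|\asymp t|G_\pm'(z)|\asymp s(t).$$
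Apply $G_-$ to the left side of the cone in (1) and $G_+$ to its right side. Disjoint disks have disjoint images under inverse branches, so this embeds the union of the two sides quasisymmetrically near $v$. A quasiconformal extension to the cone \cite{Tu} proves (1).

The points $z_\pm=G_\pm(v+\ii t)$ are distinct, have the same image under $f$, and lie at bounded hyperbolic distance. So $\dist_e(z_-,z_+)\lesssim\dist_e(z_-,H)\to0$ as $t\to0$. Thus they converge to a critical point $\hat c$, and $\dist_e(z_-,\hat c)\asymp\dist_e(z_-,z_+)$. The geodesic from $z_-$ to $z_+$ meets $f^{-1}(H)$, for otherwise its image would be a loop in $S$ with a non-closed lift. This proves (2).

By (2), the closure of a sector meets $H$ only at $\hat c$. So $\wt f$ is continuous and quasiregular. It has degree one near $H$, which proves (3).
\end{proof}

For a precritical point $y=G^k(c)$ we put $\hat y=\wt f^{-k}(\hat c)\in\partial H$.

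\section{Dynamics near the hedgehog}

Let $q_n$ be the denominators of the convergents of $\theta$, let $\ell_n=\|q_n\theta\|$, and let $n(k)$ be the least $n$ with $k\le q_{n+1}$. Let $I_n(x)$ be the arc from $x$ to $F^{q_n}(x)$, let $\delta_n(x)$ be its length, and put $x^{(n)}=x+\ii\delta_n(x)$.

\subsection{Real bounds}
\begin{lem}\label{lem:dist}
For each $L$ there are $\eps$ and $\eta$ with the following property. Let $I\subset T$ be intervals such that both components of $T\sm I$ have length at least $|I|/L$, and such that $T,\dots,G^k(T)$ cover each point of $\R/\Z$ at most $L$ times. Then $\wt G^k$ is $\eta$-quasisymmetric on the $\eps|I|$-neighborhood of $I$ in $\C$.
\end{lem}
\begin{proof}
Let $\omega_j$ be the harmonic measure of $\R\sm G^j(T)$ in $\Hp$. If $G^j(T)$ misses $\mc V$, the maximum principle on $S$ gives
$$\omega_{j+1}(\wt Gz)\le\omega_j(z)+\im z/h\le(1+C|G^jT|)\,\omega_j(z)$$
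on the lens where $\omega_j$ is small. Since $\sum|G^jT|\le L$, a block of consecutive such steps is univalent on a lens of definite angle, and Koebe's theorem applies to it. There are boundedly many other steps, and $\wt G$ is quasisymmetric.
\end{proof}

\begin{lem}\label{lem:real}
\textup{(1)} $\delta_n(y)\asymp\delta_n(x)$ for $y\in I_n(x)$, and $\delta_{n+j}/\delta_n$ is exponentially small in $j$. So $F$ is conjugate to a rotation. Write $|x-y|_\theta$ for the invariant distance.

\textup{(2)} For $|k|\le Lq_{n+1}$, the map $\wt G^k$ is $\eta$-quasisymmetric on the $\eps\delta_n(x)$-neighborhood of the arc $\{y:|y-x|_\theta\le L\ell_n\}$. Here $\eps,\eta$ depend on $L$.

\textup{(3)} If $z\in\Lambda(x,\alpha)$, $\im z\le\eps\delta_n(x)$ and $0\le k\le Lq_{n+1}$, then $G_x^k(z)$ lies at bounded hyperbolic distance from $\wt G^k(z)$. Here $\eps$ depends on $L,\alpha$.
\end{lem}
\begin{proof}
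Let $x_0$ minimize $\delta_n$, and put $M_k=G^k(I_n(x_0))$. The two neighbors $M_{\pm q_n}$ of $M_0$ are at least as long as $M_0$. By Lemma \ref{lem:dist}, $|M_{k\pm q_n}|\gtrsim|M_k|$ for $0\le k\le100q_{n+1}$. So neighboring intervals in this range are comparable. The $M_k$ with $40q_{n+1}\le k\le42q_{n+1}$ cover the circle. By Lemma \ref{lem:dist} again, $G^{q_n}$ is uniformly quasisymmetric on the union of each of them with its neighbors. Hence $\delta_n\asymp|M_k|$ there. Also $I_n(x)$ contains $I_{n+2}(x)$ and one of its neighbors. This proves (1), and (2) follows from (1) and Lemma \ref{lem:dist}.

For $z$ in a cone at $x$, we have $G_x(z)=\wt G(z)$ unless $\dist(x,\mc V)\lesssim\im z$. In that case the two points lie at bounded hyperbolic distance. Along the orbit in (3) this requires $G^j(x)$ to be within invariant distance $\ell_n$ of $\mc V$, which happens boundedly many times. Between these times we apply (2).
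\end{proof}

\subsection{Expansion}
Let $\sigma(z)=\im z/\dist(z,\mc C)$, and let $\|Df\|$ be the hyperbolic derivative.

\begin{lem}\label{lem:exp}
There are $a,h_0>0$, with $h_0\ll h$, such that every orbit $z_0,\dots,z_k$ of $f$ in $\Omega$ with heights at most $t\le h_0$ satisfies
$$\log\|Df^k(z_0)\|\ge a\sum_{j<k}\sigma(z_j)^2-Ct^2.$$
\end{lem}
\begin{proof}
The map $f$ is a covering over the ring $S/\Z$. The metric of this ring exceeds that of $\Omega$ by a factor $1+O((\im z)^2)$, and $\im f(z)\le d\im z$. Removing a point at hyperbolic distance $r$ from $z$ increases the metric at $z$ by a factor at least $1+ce^{-2r}$. So Lemma \ref{lem:sing}(2) gives
$$\log\|Df(z)\|\ge2a\,\sigma(z)^2-b(\im z)^2 .$$
Fix a large $n$. Call $j$ a \emph{passage} if $\re z_j$ is within invariant distance $2\ell_n$ of $\mc C$. If $h_0$ is small, any $2q_{n+1}$ consecutive times include a passage. Let $j$ be the first passage at or after time $l$. Koebe's theorem, as in Lemma \ref{lem:dist}, gives
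$$\im z_l/\delta_n(\re z_l)\asymp\im z_j/\delta_n(\re z_j)\lesssim\sigma(z_j).$$
So the sum of $(\im z_l)^2$ over these $l$ is $\lesssim\sigma(z_j)^2\max\delta_n$. For large $n$ it is absorbed by the gain at time $j$. The times after the last passage cost $O(t^2)$.
\end{proof}

\begin{lem}\label{lem:tip}
If $|x-G^k(c)|_\theta\le L\ell_{n+1}$ with $c\in\mc C$ and $|k|\le Lq_{n+1}$, then $\delta_{n+1}(x)\asymp\delta_n(x)$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:real} it suffices to bound $M=\log(\delta_n(c)/\delta_{n+1}(c))$. Put $q=q_{n+1}$ and $x=F^q(c)$. The vertical segment over $x$ between heights $\eps\delta_{n+1}(x)$ and $\eps\delta_n(x)$ has length $M+O(1)$. Along its image under $G_x^q$, the function $\log|z-c|$ varies by $M-O(1)$. There the length element is at least $|d\log|z-c||/\sigma$, and $f^q$ expands it by at least $(1-o(1))(1+a\sigma^2)$ as $n\to\infty$. We may take $a\le1$, so that $(1+a\sigma^2)/\sigma\ge1+a$. Thus $M+O(1)\ge(1+a/2)M$.
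\end{proof}

\subsection{Shadowing}
For large $n$ consider the Jordan domains
$$U_n(t)=H\cup\{z:\im z<t\,\delta_n(\re z)\},\qquad U_n=U_n(1).$$
Let $d_n$ be the Poincar\'e metric of $U_n$. Its density is comparable to $1/\dist_e(\cdot,\partial U_n)$. By Koebe's theorem, $\dist_e(\cdot,\partial U_n)\asymp_t\dist_e(\cdot,\partial U_n(t))$ on $U_n(t/2)$. Likewise, the density of $d_n$ is at most a constant times the hyperbolic density on $U_n(1/2)\sm H$, and is comparable to it on $U_n(1/2)\sm U_n(t)$. So $\partial U_n(1/2)$ is covered by $O(q_{n+1})$ unit $d_n$-balls. By the isoperimetric inequality,
\begin{equation}\label{eq:area}
\text{the $d_n$-area of $U_n(1/2)$ is }O(q_{n+1}).
\end{equation}

\begin{lem}\label{lem:shadow}
Fix $L$, $\alpha$ and a precritical point $y$. There are $\eps,\eta$ such that the following holds for large $n$, for $0\le k\le Lq_{n+1}$ and for $t\le\eps$.

\textup{(1)} $\wt f^{\pm k}$ maps each $d_n$-ball of radius $\eps$ centered in $U_n(\eps)$ $\eta$-quasisymmetrically onto a set of $d_n$-diameter $\asymp1$.

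\textup{(2)} $\Lambda(y,\alpha)\cap U_n(t)$ lies within $d_n$-distance $\eta(t)$ of $\hat y$.

\textup{(3)} If $w\in U_n(t)$, then $f^k(w)\in U_n(\eta(t))$ and $d_n(f^kw,\wt f^kw)\le\eta(t)$.

\textup{(4)} Any orbit of $f$ of length $k$ visits the $d_n$-ball of radius $\eps$ about $\hat y$ boundedly many times. So all pullbacks of this ball under $f^k$ have bounded degree.

\textup{(5)} If a connected set $E$ meets $U_n(t)$ and $f^k(E)$ has $d_n$-diameter at most $t$, then $E$ has $d_n$-diameter at most $\eta(t)$.
\end{lem}
\begin{proof}
(1) By Lemma \ref{lem:real}(2), both $\wt f^{k}$ and $\wt f^{-k}$ are uniformly quasiconformal embeddings of $U_n(2\eps)$ into $U_n(1/2)$. The claim follows after decreasing $\eps$.

(2) Put $z_j=y+\ii2^{-j}\eps\delta_n(y)$. Call $j$ \emph{$\tau$-wide} if $\dist_e(z_j,H)\ge\tau\dist_e(z_j,\partial U_n)$. Take hyperbolic balls of a fixed small radius about the points $\wt f^k(z_j)$, for $j\ge0$ and $0\le k<q_{n+1}$. They lie in $U_n(1/2)$ and have bounded overlap, by Lemma \ref{lem:real}(2). If $j$ is $\tau$-wide, each of them has $d_n$-area at least $c(\tau)$, by (1). So \eqref{eq:area} bounds the number of $\tau$-wide indices in terms of $\tau$.

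Recall that $\dist_e(z_j,\hat y)\asymp\dist_e(z_j,H)$. Hence, for a small fixed $\tau$, all other $z_j$ are within $d_n$-distance $1$ of $\hat y$. So the whole sequence has bounded $d_n$-diameter, and $\dist_e(z_j,H)\lesssim\dist_e(z_0,H)$. By Lemma \ref{lem:tip}, every small height over $y$ is comparable to some $\delta_n(y)$. So the last estimate shows that $\dist_e(z_j,H)$ decreases in $j$, up to a constant factor. With the bound on wide indices for arbitrary $\tau$, this gives (2).

(3), (4) The point $f^j(\hat y)$ lies at bounded $d_n$-distance from $\wt f^j(z_0)$. The latter points are uniformly separated for any $q_{n+1}$ consecutive $j$. Hence
\begin{equation}\label{eq:count}
\text{a unit $d_n$-ball contains $f^j(\hat y)$ for boundedly many $j\le Lq_{n+1}$.}
\end{equation}
The orbit of $w$ follows $\wt f$ except when it visits a sector. At a visit the point is $d_n$-close to some $\hat c$, by (2). Its image under $f$ is then close to $f(\hat c)$, because $f$ is locally a power map and equals $\wt f$ on the continuum $H$. So (3) holds up to the $\nu$-th visit, with $\eta$ depending on $\nu$. During this time the orbit stays close to the orbit of the first critical point it approached. By \eqref{eq:count}, $\nu$ is bounded once $t$ is small. This proves (3). Now (4) follows from (1), (3) and \eqref{eq:count}.

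(5) Take $w\in E\cap U_n(t)$. By (3), $f^k$ maps a $d_n$-ball of fixed radius about $w$ into $U_n$. It agrees with $\wt f^k$ on a continuum of definite size in that ball. Indeed, if $w$ is close to $H$, take a subcontinuum of $H$. Otherwise a smaller ball about $w$ never meets a sector, by (1) and (2). So, in Poincar\'e coordinates, these maps form a normal family without constant limits. The claim follows.
\end{proof}

\begin{cor}\label{cor:J}
No critical point in $H$ is periodic. The forward and backward orbits of $\hat c$ in $H$ are dense in $\partial H$, and $\partial H\subset J_f$.
\end{cor}
\begin{proof}
Every critical point in $H$ is some $\hat c$, by Lemma \ref{lem:sing}(3). So the first claim follows from \eqref{eq:count}. Each point of $\partial U_n(1/2)$ lies at bounded $d_n$-distance from both orbits, which gives density. In particular $\hat c$ is recurrent. A recurrent, non-periodic critical point lies in $J_f$.
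\end{proof}

Thus a Fatou component that meets $H$ lies in $H$. It is periodic because $f|_H$ is injective, so there are finitely many of them.

\subsection{Contraction}
\begin{lem}\label{lem:contr}
Fix $L$. There are $\mu<1$ and $\eps,r_0>0$ with the following property. Let $z_j,\zeta_j$, $0\le j\le k\le Lq_{n+1}$, be obtained from $z_0,\zeta_0$ by the same sequence of inverse branches $S\to\Hp$. Suppose that
$$\im z_j\le h_0,\qquad|z_j-\zeta_j|\le r_0,\qquad\zeta_j\in U_n(\eps),\qquad z_0\notin U_m .$$
If $k\ge q_n$, then $\|Df^k(z_k)\|\gtrsim\mu^{m-n}$.
\end{lem}
\begin{proof}
Fix a small $\alpha$, so that the cones $\Lambda(c,\alpha)$, $c\in\mc C$, contain the sectors. Call $j$ an \emph{event} if $z_j$ or $\zeta_j$ lies in one of these cones. By Lemma \ref{lem:shadow}(2),(4), boundedly many events are caused by $\zeta$. We show that the window $[20q_{l+1},41q_{l+1}]$ contains an event whenever $l\ge m$ is large and $l\le n-C$. Windows whose indices differ by at least four are disjoint, so Lemma \ref{lem:exp} then finishes the proof.

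Fix $v\in\mc V$. If $j+1$ is not an event, then both points move by $\wt G$, and $z_j\notin\Lambda(v,\alpha')$, where $\alpha'\to0$ as $\alpha\to0$. Moreover $v$ does not separate $\re z_j$ from $\re\zeta_j$, since $G_-\ne G_+$. We claim that, after $5(q_1+\dots+q_{l+1})\le20q_{l+1}$ steps without events,
\begin{equation}\label{eq:close}
|z-\zeta|\le C_1\delta_l(\re\zeta)\qquad\text{and}\qquad z\in U_l(\eta(\alpha')).
\end{equation}
The first inequality holds at a fixed large level if $r_0$ is small. We deduce both statements at level $l$ from the first one at level $l-1$.

Since $\zeta$ follows a real orbit closely, within $5q_{l+1}$ steps there are times $j$ and $j+q_l$ at which $\re\zeta$ lies on opposite sides of $v$, at invariant distance at most $3\ell_l$. Then $|z_j-v|\lesssim\delta_{l-1}(v)\asymp\delta_l(v)$, so $\im z_j\lesssim\alpha'\delta_l(v)$. By Lemma \ref{lem:real}(2) at level $l-1$, the point $z_{j+q_l}$ is within $\eta(\alpha')\delta_l(v)$ of $G^{q_l}(\re z_j)$. As $\re z$ must also change sides, $|\re z_j-v|_\theta\le2\ell_l$. Lemma \ref{lem:real}(2) at level $l$ now gives \eqref{eq:close}, with a constant independent of $C_1$ once $\alpha$ is small.

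So a window without events contains a time $j$ with $z_j\in U_l(\eta(\alpha'))$. For small $\alpha$, Lemma \ref{lem:shadow}(3) then puts $z_0$ in $U_m$, a contradiction.
\end{proof}

\begin{cor}\label{cor:cone}
\textup{(1)} Fix $L$, let $m\le n$ be large, and suppose $\delta_l(x)\le L\delta_{l+1}(x)$ for $m\le l<n$. Let $z$ be within hyperbolic distance $L$ of $x^{(m)}$, and let $k\le Lq_{n+1}$. Then $G_x^k(z)$ is defined and lies at bounded hyperbolic distance from $(G^kx)^{(l)}$, where $l=\min(n,\max(m,n(k)))$.

\textup{(2)} Let $Z$ be a cone at a precritical point $y$, truncated at a small height. Then $G_y^k(Z)$ lies in a cone of fixed aperture at $G^k(y)$, has height $\lesssim\delta_{n(k)}(G^ky)$, and has Euclidean diameter tending to zero.
\end{cor}
\begin{proof}
Join $z$ to $x^{(m)}$, and then vertically to $\zeta=x+\ii\eps\delta_l(x)$. Lemma \ref{lem:real}(3) controls the pullbacks of $\zeta$. By induction on $k$, the pullbacks of the whole path have small height and diameter in $\Hp$. So Lemmas \ref{lem:exp} and \ref{lem:contr} apply. The segment from $x^{(p)}$ to $x^{(p+1)}$ pulls back with length $O(\mu^{l-p})$, and summing gives (1).

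Statement (2) follows from (1) and Lemma \ref{lem:tip}. For the diameter, use Lemma \ref{lem:shadow}(1),(2) and the fact that $\dist_e(\cdot,\partial U_n)\to0$ uniformly on $\partial H$.
\end{proof}

\section{Limbs and local pullbacks}

We use the following standard fact; compare \cite[Lemma 3.3]{Ze}.

\begin{lem}\label{lem:shrink}
Let $D_j'\Subset D_j$ be uniformly bounded Jordan domains, with the moduli of $D_j\sm\ol{D'_j}$ bounded below. Let $E_j$ be connected, with $f^{t_j}(E_j)\subset D_j'$, $t_j\to\infty$ and $\dist_e(E_j,J_f)\to0$. If the pullbacks of $D_j$ containing $E_j$ have bounded degree, then $\diam_eE_j\to0$.
\end{lem}
\begin{proof}
The set $E_j$ has bounded Poincar\'e diameter in the pullback. If $\diam_eE_j\not\to0$, then infinitely many pullbacks contain a fixed disk about a point of $J_f$. But such a disk contains escaping points.
\end{proof}

\subsection{Shrinking of limbs}
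Let $A_k$ be the component of $f^{-k}(H)$ containing $H$. It is a full, forward invariant continuum. An orbit near $H$ can only enter $H$ through a sector. So near $\R/\Z$ the set $f^{-k}(H)\sm H$ lies in finitely many cones at precritical points. As $A_k$ is full, each component of $A_k\sm H$ accumulates at exactly one of these points. The union of those accumulating at $y$ is the \emph{limb} of $A_k$ at $y$. Its closure is obtained by adding the \emph{root} $\hat y$.

Fix $c\in\mc C$, put $y_k=G^k(c)$, and let $B_k=B_k(c)$ be the limb of $A_{k+1}$ at $y_k$. The sets $\ol{B_k}$ are full and disjoint. So there is $k_0$, common to all $c$, such that $\ol{B_k}$ contains no critical value for $k\ge k_0$. For these $k$, the map $f:B_{k+1}\to B_k$ is a homeomorphism.

\begin{prop}\label{prop:limbs}
The limb $B_k$ lies in a cone of fixed aperture at $y_k$, has height $\lesssim\delta_{n(k)}(y_k)$, and has Euclidean diameter tending to zero. For large $k$ we have $B_{k+1}=G_{y_k}(B_k)$.
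\end{prop}
\begin{proof}
Choose $k_1>k_0$ such that $A_{k_0+1}$ has no limb at $y_k$ for $k\ge k_1$. Put $s=k_1+1$, $y=y_{k_1}$, $B^j=B_{k_1+j}$ and $B=B^0\subset f^{-s}(H)$. Let $n$ be large, let $N=q_{n+1}$, and let
$$T=A_{k_0+1}\cup B_0\cup\dots\cup B_{k_1+N}.$$
This is a full, forward invariant continuum, and $f(T\sm B^{j+1})\subset T\sm B^j$. All constants below are independent of $n$.

Take small constants $\kappa\ll\eps\ll\eps_1$, and define
$$\varrho(w)=\dist_e\big(w,\C\sm f^{-s}(U_n(\eps))\big),\qquad R(w)=\max\{\varrho(w),\dist_e(w,T\sm B)\}.$$
Cover $\ol B$, with bounded overlap, by Euclidean disks $D_i=\D(w_i,\kappa R(w_i))$, where $w_i\in\ol B$ and $1\le i\le M$. Call $D_i$ a \emph{root disk} if $w_i\in U_n(\eps_1)$.

Points beside a wide cone at $y$ follow $\wt f$ for $s$ steps. Together with Lemma \ref{lem:shadow}, this gives $R\asymp\dist_e(\cdot,\partial U_n)$ on $\ol B\cap U_n(\eps_1)$, and $R\lesssim\dist_e(\cdot,H)$ on the rest of $B$. So there are boundedly many root disks, and the doubles of the other disks are hyperbolically small subsets of $\Omega$.

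A \emph{cell} of generation $j\le N$ over $D_i$ is a component of $f^{-j}(D_i)$ that meets $B^j$.

\medskip\noindent
\emph{Step 1. Each generation has boundedly many cells over $D_i$, and the corresponding pullbacks of $2D_i$ have bounded degree. The cells of all generations together have bounded overlap.}

First consider the disks with $R(w_i)=\varrho(w_i)$. Let $W$ be the filled union of the disks $\D(w,2\kappa\varrho(w))$, $w\in\ol B$. Then $f^s(W)\subset U_n(\eps)$. These disks meet $\ol{U_n(\eps_1)}$ only in a small $d_n$-ball about $\hat y$. So does $W$: from any other point of $U_n(\eps_1)$ one can reach infinity by going to $\partial U_n(\eps_1)$, then along it away from the cone at $y$, and then along a fixed path outside $f^{-s}(H)$. By Lemma \ref{lem:shadow}(3),(4), an orbit of length $N$ visits $W$ boundedly many times. Hence the components of $f^{-j}(W)$ containing $B^j$ have bounded degree and bounded overlap, as required.

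For the other disks, let $u_j$ be the harmonic measure of $B^j$ in $\hat\C\sm T$, extended by $1$ on $B^j$ and by $0$ on $T\sm B^j$. Then $\sum u_j\le1$. Let $\gamma_j$ be the largest value of $u_j$ at a critical value, including $\infty$. Thus $\sum\gamma_j\le d$.

Suppose $\gamma_j<1/2$. The prime ends on $B^j$ form an arc, so $\{u_j>\gamma_j\}\sm T$ is a lens over that arc. It contains no critical value. So the inverse branch $g:B^j\to B^{j+1}$ extends over the lens, and maps it outside $T$. By the maximum principle,
$$1-u_{j+1}\circ g\le(1-u_j)/(1-\gamma_j).$$
The product of these factors is at most $4^d$. By Beurling's estimate, $1-u_0<4^{-d}/2$ on $\D(w_i,\kappa'R(w_i))$ for a small $\kappa'$. As long as $\gamma_j<1/2$, this disk therefore has only one pullback meeting the next limb. That pullback is univalent and lies in $\{u_{j+1}>1/2\}$.

There are at most $2d$ steps with $\gamma_j\ge1/2$. At such a step, the number and the degrees of the pullbacks grow by a factor at most $d$, and the pullbacks still avoid $T\sm B^{j+1}$. Decrease $\kappa'$ by a definite factor. Since the degree is bounded, the smaller pullbacks are surrounded by annuli of large modulus in the old ones. Beurling's estimate then restores $1-u_{j+1}<4^{-d}/2$ on those that meet $B^{j+1}$. We take $2\kappa$ below the last $\kappa'$. The sets $\{u_j>1/2\}$ are disjoint, so Step 1 is proved.

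\medskip
Write $|e|$ for the hyperbolic diameter of a non-root cell. Fix $h_1\ll h_0$. The \emph{origin} of $e$ is the first of $e,f(e),\dots$ that has generation $0$ or reaches height $h_1$. Origins of positive generation are called \emph{outer}. By Lemma \ref{lem:exp}, $|e|\lesssim|o|$ if $o$ is the origin of $e$. By Step 1, $(\diam_ee)^2\lesssim\operatorname{area}e$, and hence
\begin{equation}\label{eq:outer}
\sum_{o\text{ outer}}|o|^2\lesssim1.
\end{equation}
Also, the cells over one disk form boundedly many backward orbits.

\medskip\noindent
\emph{Step 2. $M\lesssim n$.}

Let $\mc N$ be a thin hyperbolic neighborhood of $B\sm U_n(\eps_1)$, of fixed width. We choose it to avoid $A_{k_0+1}$, the other limbs $B_k$ with $k\le k_1+s$, and the critical points of $f^s$ outside $f^{-s}(H)$. Give a cell $e$ of generation $j>s$ that meets $\mc N$ the weight
$$\omega(e)=\diam_ee\big/\inf_e\big(\dist_e(\cdot,B)+\varrho\big).$$
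A non-root cell has a Koebe neighborhood avoiding $f^{-s}(H)$, so $\omega(e)\lesssim|f^s(e)|\lesssim1$. For a root cell, either the Koebe neighborhood avoids $f^{-s}(H)$, or it lies in $f^{-s}(U_n(\eps))$ by Lemma \ref{lem:shadow}(5). So again $\omega(e)\lesssim1$. Let $S_j$ be the total weight of generation $j$.

Let $r$ be small, and call a non-root disk \emph{fine} if $|D_i|<r$. By Lemma \ref{lem:tip}, there are $O(n/r^2)$ other disks. If $D_i$ is fine, some $B^j$ with $j>s$ comes within $R(w_i)$ of $w_i$. Call such a $j$ \emph{close}. The limb $B^j$ runs from there out of $\mc N$, so $S_j\gtrsim\log(1/r)$. Moreover, the cells of generation $j$ that meet $\D(w_i,2R(w_i))$ have total diameter at least $R(w_i)$. For a given cell $e$, the sum of $\diam_ee/R(w_i)$ over these $i$ is dominated by a geometric series, and is $O(\omega(e))$. Hence
$$M\lesssim n/r^2+\sum_{j\text{ close}}S_j .$$

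For close $j$, the root cells contribute $O(1)$ to $S_j$, which is negligible. Split the sum of $|f^s(e)|$ over the other weighted cells as $S_j'+S_j''$, according as the origin of $f^s(e)$ has generation $0$ or is outer. Then $S_j\lesssim S_j'+(S_j'')^2/\log(1/r)$.

If a cell below height $h_1$ meets $\mc N$, then it or one of its first $s$ images lies in a fixed cone at a singular point. By Lemma \ref{lem:exp}, along a backward orbit with a given origin, the diameters decrease geometrically in the number of visits to $\mc N$. With \eqref{eq:outer} and the Cauchy--Schwarz inequality, we get
$$\sum_jS_j'\lesssim\sum_i|D_i|\lesssim n/r^2+rM,\qquad\sum_j(S_j'')^2\lesssim M,$$
where $i$ runs over the non-root disks. So $M\lesssim n/r^2+(r+1/\log(1/r))M$. Fixing $r$ small proves Step 2.

\medskip\noindent
\emph{Step 3. Conclusion.}

Let $q_n\le j\le q_{n+1}$. We claim that $\sum|e|^2\lesssim1$ over the non-root cells of generation $j$. For cells with outer origin this is \eqref{eq:outer}. The non-root disks centered in $U_{n-1}(\eps_1)$ have bounded total hyperbolic area, by Lemma \ref{lem:tip}. For the remaining disks, all cells of generation at most $q_n$ avoid some $U_{n-1}(t)$, with $t$ fixed, by Lemma \ref{lem:shadow}(3). So they lie in a region of hyperbolic area $O(q_n)$, and the sum is bounded for one of these generations. By Lemma \ref{lem:exp} it remains bounded at generation $j$, for the cells whose origin still has generation $0$. This proves the claim.

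By Step 2, $\sum|e|\lesssim\sqrt n$. Each of the boundedly many root cells either has bounded hyperbolic diameter or lies in $U_n$, by Lemma \ref{lem:shadow}(5). Since $\ol{B^j}$ is connected and meets $H$, it lies within hyperbolic distance $O(\sqrt n)$ of $U_n$. But $\max\delta_n$ is exponentially small in $n$. Hence the height of $B_k$ tends to zero.

So $B_{k+1}=G_{y_k}(B_k)$ for $k\ge k_2$, say. Each point of $B_{k_2}$ is joined to a small truncated cone $Z$ at $y_{k_2}$ by a path of bounded length hyperbolically close to $B_{k_2}$. By Lemma \ref{lem:exp}, the pullbacks of these paths stay close to the limbs and have bounded length. By Lemma \ref{lem:contr}, their lengths tend to zero. Corollary \ref{cor:cone}(2), applied to $Z$, completes the proof.
\end{proof}

\subsection{Arbitrary local pullbacks}
\begin{lem}\label{lem:tail}
Let $Z_0$ be a cone at a precritical point $y$, truncated at height $\delta_m(y)$ with $m$ large. Let $Z_{j+1}$ be any component of $f^{-1}(Z_j)$. Then there is $j^*\le\infty$ with the following properties.

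\textup{(1)} For $j<j^*$, the height and the Euclidean diameter of $Z_j$ tend to zero as $\max(m,j)\to\infty$, uniformly over all choices.

\textup{(2)} If $j^*<\infty$ and $\eps>0$, then $Z_{j^*}$ is a union of at most $C(\eps)$ connected sets of hyperbolic diameter less than $\eps$.
\end{lem}
\begin{proof}
Let $w_j$ be the corresponding preimage of $\hat y$, and put $n=\max(m,n(j))$. Fix a small $t$. Let $j^*$ be the first $j$ with $w_j\notin U_n(t)$.

Let $j<j^*$. By Lemma \ref{lem:shadow}(2),(3),(5), the first $j$ pullbacks of $Z_0\cap U_n(t)$ are $d_n$-small and lie in $U_n(\eta(t))$. Argue as in Corollary \ref{cor:cone}, with $\zeta=y+\ii t\delta_n(y)$. The part of $Z_0$ between heights $\delta_{p+1}(y)$ and $\delta_p(y)$, for $p<n$, pulls back with hyperbolic diameter $O(\mu^{n-p})$. This gives (1).

These bounds survive one more step. So for (2) it remains, by Lemma \ref{lem:exp}, to treat the part of $Z_0$ in a very small $d_n$-ball about $\hat y$. A small ball of fixed radius has a pullback at $w_{j^*}$ that avoids $H$, by Lemma \ref{lem:shadow}(5). This pullback has bounded degree. So a much smaller ball has a hyperbolically small pullback.
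\end{proof}

\begin{prop}\label{prop:local}
Let $X\supset H$ be a full, forward invariant continuum, in which every point of height at least $h_0/2$ is eventually mapped into $H$. Then $X$ has a neighborhood $Y$ with the following property. Let $V_j$ be distinct Fatou components with $f^t(V_j)\subset Y$ for $0\le t\le t_j$, where $t_j\to\infty$. Suppose that the sets $f^{t_j}(V_j)$ either shrink to a point of $\Omega$, or all equal one component $V\subset f^{-k}(H)\sm H$. Then $\diam_eV_j\to0$.
\end{prop}
\begin{proof}
Choose a Jordan domain $Y'\supset X$ containing no critical value outside $X$. The critical values in $Y'$ land in $H$ within $s_0$ steps, say.

We claim that, for small $\eps$ and $Y$, a hyperbolic ball of radius $2\eps$ stays hyperbolically small, and inside $Y'$, when pulled back along any orbit in $Y$. Cover the points of $X$ of height at least $h_0/2$ by finitely many disks. We choose each disk so that some iterate maps it very close to $H$: so close that sets of hyperbolic diameter $1$ there have tiny pullbacks under this iterate. By induction on the time, the pullback of the ball is then tiny at each visit to one of these disks. Between visits, Lemma \ref{lem:exp} applies. This proves the claim.

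The $t$-th pullback can contain a critical value only if $t<s_0$, so the degree is bounded. Lemma \ref{lem:shrink} now settles the first case.

In the second case, cover $V$ by finitely many such balls of radius $\eps$ and at most one cone $Z_0$ as in Lemma \ref{lem:tail}. Since $f^{-k}(H)$ is full, we can arrange that their filled union $O$ avoids $H$. Pull this cover back along the orbit of $V_j$, keeping the sets that meet the orbit. When a pullback of $Z_0$ reaches its time $j^*$, replace it by the pieces of Lemma \ref{lem:tail}(2).

All these sets stay in $Y'$. After $t$ steps, their filled union is mapped into $O$ by $f^t$. So for $t\ge s_0$ it contains no critical value, and each set has only one relevant pullback. Hence $V_j$ is covered by boundedly many sets. Their diameters tend to zero, by Lemma \ref{lem:tail}(1) and Lemma \ref{lem:shrink}.
\end{proof}

\section{Puzzles and ends}\label{sec:puzzle}

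We first note a fact about filling. Let $X\subset K_f$ be compact and forward invariant, with $\partial X\subset J_f$. Suppose that all its points, except possibly one cycle, are eventually mapped into $H$. Then the same holds after filling $X$. Indeed, an added Fatou component lands on a periodic component $U$ with $\partial U\subset X$. Recurrent points are dense in $\partial U$: use periodic points for a basin \cite{RY}, and invariance of harmonic measure for a Siegel disk. So $\partial U\subset H$, and $U\subset H$.

Let $A$ be the filled union of $A_{k_0+1}$ and all limbs $B_k(c)$, $c\in\mc C$. By Proposition \ref{prop:limbs}, it is a forward invariant continuum. All its points are eventually mapped into $H$.

\subsection{Barriers}
Fix $c\in\mc C$. Choose $w_0\in\partial B_0$ of very small height, and a small disk $D$ about it. Let $\Phi$ be the local inverse of $f$ that sends $f(w_0)\in\partial H$ to $w_0$. By Proposition \ref{prop:limbs}, we have $G_c^j(D\cap f^{-1}(H))\subset B_j$ for all $j$.

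By Corollary \ref{cor:J}, there are arbitrarily large $k$ with $\hat y_k$ very close to $f(w_0)$. For such a $k$, the map $g=\Phi\circ G_c^k$ sends $D$ compactly into itself, and $Q=\Phi(\ol{B_k})\subset D$. The fixed point $b$ of $g$ is a repelling periodic point of $f$, and its orbit has height less than $h_0/2$. The point $w=\Phi(\hat y_k)$ lies in $Q\cap B_0$, and $g(w)\in Q\cap g(Q)$. So
$$Q^\infty=\{b\}\cup\bigcup_{i\ge0}g^i(Q)$$
is a continuum in $K_f\sm H$ joining $B_0$ to $b$.

A periodic external ray $R_0$ lands at $b$ \cite{Mi}. For $j\ge0$, let $R_j$ be its pullback landing at $b_j=G_c^j(b)$. Put
$$\beta_j=B_j\cup G_c^j(Q^\infty),\qquad C_j=\beta_j\cup R_j.$$
We call the sets $C_j$ \emph{barriers}. Each $\beta_j$ lies in a cone of fixed aperture at $y_j$, and its height tends to zero. We need the following fact:
\begin{equation}\label{eq:noloop}
\text{no continuum in $K_f\sm H$ meets two different limbs $B_j$, $B_{j'}$.}
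\end{equation}
Otherwise $K_f$ would separate one of the arcs between $y_j$ and $y_{j'}$ from infinity. But each arc carries arbitrarily small limbs, which have escaping points next to them.

So the barriers are disjoint. Two barriers $C_j,C_{j'}$ separate the two arcs between $y_j$ and $y_{j'}$. We call the complementary component adjacent to such an arc its \emph{wedge}. Any other barrier $C_i$ lies in the wedge of the arc containing $y_i$. In particular, the angles of the rays $R_j$ are cyclically ordered like the points $y_j$.

\begin{prop}\label{prop:rays}
For every neighborhood $Y$ of $A$ there is $p>0$ such that, for all large $i$, the part of $C_i$ of potential less than $p$ lies in $Y$.
\end{prop}
\begin{proof}
\emph{Step 1. Location of the barriers.} By Lemma \ref{lem:shadow}(3), there is a small $\eps$ such that $R_j$ avoids $U_n(\eps)$ when $n$ is large and $j\le4q_{n+1}$. Let $y_i\in[y_j,y_{j'}]$ with $j,j'\le4q_{n+1}$. A point of $U_n(\eps)$ outside the cones at $y_j$ and $y_{j'}$ is joined vertically to $\R$ without crossing $C_j\cup C_{j'}$. Therefore
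\begin{equation}\label{eq:loc}
\dist(\re z,[y_j,y_{j'}])\lesssim\im z\qquad\text{for }z\in C_i\cap U_n(\eps).
\end{equation}
In particular $|\re z-y_i|_\theta\le2\ell_n$ for such $z$.

Put $K_n=q_1+\dots+q_{n+1}-j_0$. For large $n$, the arcs $J_n=[y_{K_{n-1}},y_{K_n}]$ have invariant length $\ell_{n+1}$ and decrease to a point $y^*$. Choose $j_0\ge0$ so that the forward $F$-orbit of $y^*$ avoids $\mc C$. By Lemma \ref{lem:tip}, $\delta_n\asymp\delta_{n+1}$ on $J_n$.

Let $m<N$ be large and let $y_i\in J_{N-1}$. For $m\le n<N$, apply \eqref{eq:loc} with the arc $J_n$ to the points of $U_n(\eps)\sm U_{n+1}(\eps)$. This gives
\begin{equation}\label{eq:stolz}
C_i\cap U_m(\eps)\subset\Lambda(y_i,\alpha)\cup U_N(\eps),
\end{equation}
with $\alpha$ independent of $m$ and $N$.

\emph{Step 2. Pulling back lowers the rays.} Choose $m$ large in terms of $Y$, and put $h_*=\eps\min\delta_m/2$. Then choose $s$ large, and finally $N$ very large. Let $i$ be large with $y_i\in J_{N-1}$. Choose $i'$ with $y_{i'}\in J_{N-1}$ and $q_{N+1}\le i'-i\le3q_{N+1}$. Let $\gamma_i$ be the arc of $R_i$ from $b_i$ to its first point of height $h_*$. For $i\le j\le i'$, let $\gamma_j$ be its pullback to $R_j$. We claim that all $\gamma_j$ lie in $Y$, and that $\gamma_{i'}$ has height less than $h_*/2$.

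Call a point \emph{safe} at time $j$ if it lies within a fixed hyperbolic distance of $y_j^{(l)}$, where $m\le l\le N$ and $\delta_n(y_j)\asymp\delta_{n+1}(y_j)$ for $l\le n<N$. Its later pullbacks under the branches $G_{y_j},G_{y_{j+1}},\dots$ are also called safe. Corollary \ref{cor:cone}(1) controls safe points up to time $i'$, and they lie in $Y$. By \eqref{eq:stolz}, every point of $\gamma_i$ is safe or lies in $U_N(\eps)$. Suppose this holds for $\gamma_j$. Then $\gamma_{j+1}=G_{y_j}(\gamma_j)$, and there are two cases.

Suppose that $y_j$ is at invariant distance more than $3\ell_N$ from $\mc V$. By \eqref{eq:loc}, the points of $\gamma_j\cap U_N(\eps)$ move by $\wt G$. Each of them stays in $U_N(\eps)$ or becomes safe with $l=N$.

Otherwise $y_j$ is close to some $v\in\mc V$, and we take $s+1$ steps at once. Put $c'=G(v)$ and $y'=G^s(c')$. The arc $\gamma_j$ lies in the simply connected union of a small truncated cone at $v$ and the box
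$$Z'=\{z\in U_N(\eps)\sm H:|\re z-v|_\theta\le5\ell_N\}.$$
Corollary \ref{cor:cone} defines the branch $G_{y_j}^{s+1}$ on the cone. It extends over $Z'$, which contains no critical value of $f^{s+1}$ when $N$ is large. So safe points remain safe.

For $1\le t\le s+1$, the $t$-th pullback of $Z'$ is a connected subset of $f^{-t}(U_N)$. Near $\R$, each of its points lies in $\wt G^t(Z')$, or else in the image of a sector under an earlier iterate of $\wt G$. So, as $N\to\infty$, this pullback lies in an arbitrarily small neighborhood of $H\cup B_{t-1}(c')$, and hence in $Y$.

For $t=s+1$, the points outside $\wt G^{s+1}(Z')$ lie in a cone at $y'$, and have height $\lesssim\delta_{n(s)}(y')$. The aperture is independent of $s$. This follows from Lemma \ref{lem:real}(2) below a small multiple of $\delta_{n(s)}(y')$, and from Proposition \ref{prop:limbs} above it. Since $|y_{j+s+1}-y'|_\theta\le3\ell_N$, Lemma \ref{lem:tip} shows that each point of the last pullback of $Z'$ lies in $U_N(\eps)$ or is safe with $l\ge n(s)$.

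By the choice of $y^*$, the time $i'$ does not fall inside such a block of $s+1$ steps. At time $i'$, Corollary \ref{cor:cone}(1) bounds all heights by $C\max\delta_{n(s)}<h_*/2$. This proves the claim.

\emph{Step 3. Rays of small potential are slow.} Let $p_i$ be the potential at which $R_i$ first reaches height $h_*$. By Step 2, $R_{i'}$ climbs from below $h_*/2$ to $h_*$ between the potentials $d^{i-i'}p_i$ and $p_{i'}$. An arc of a ray whose potentials have bounded ratio has bounded Poincar\'e length in the basin of infinity. So its Euclidean diameter tends to zero with the potential. Hence $p_{i'}\ge\min(2p_i,p_*)$ for some $p_*>0$ independent of $i$.

Iterating $i\mapsto i'$, we eventually get $p_i\ge p_*$. Step 2 then proves the proposition with $p=d^{-3q_{N+1}}p_*$.
\end{proof}

\begin{cor}\label{cor:wedge}
Let $Y$ be a Jordan domain containing $A$. If $j,j'$ are large and a wedge between $C_j$ and $C_{j'}$ has small angular width, then $K_f$ meets its closure only inside $Y$. In particular, for large $j$, every continuum in $K_f\sm H$ that meets $B_j$ lies in $Y$.
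\end{cor}
\begin{proof}
This part of $K_f$ is enclosed by $H$, the two barriers below a fixed potential, and a short equipotential arc. Apply Proposition \ref{prop:rays} to a smaller neighborhood of $A$.

For $x\in\R/\Z$, let the \emph{gap} at $x$ be the intersection of the angular intervals of all wedges over open arcs containing $x$. Distinct gaps have disjoint interiors. So the gap at $y_j$ is short for large $j$, and the last claim follows from \eqref{eq:noloop}.
\end{proof}

\subsection{Ends}
Let $A^*$ be the filled union of $A_{k_0+1}$ and $\beta_0,\dots,\beta_k$, where $k$ is the integer used to define $b$. Since $f(\beta_0)\subset H\cup\beta_k$, this continuum is forward invariant. Its boundary lies in $J_f$. All its points outside the cycle of $b$ are eventually mapped into $H$.

Let $\Gamma$ be the union of $A^*$ and the cycle of $R_0$. The \emph{puzzle pieces} of depth $0$ are the components of the complement of $\Gamma$ inside the equipotential of level $1$. The pieces of depth $m$ are the components of their preimages under $f^m$. There are finitely many pieces of each depth. They are simply connected, and any two are nested or disjoint. A bounded Fatou component lies either in a piece of depth $m$ or in $f^{-m}(A^*)$.

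\begin{proof}[Proof of Theorem \ref{th:puzzle}]
First let an end $E=\bigcap\ol{P_m}$ meet $H$ at a point $u$. By Corollary \ref{cor:J}, after applying an iterate we may assume that the orbit of $u$ avoids the critical points. Choose $z_m\in P_m$ tending to $u$. Along a subsequence they converge in the external coordinate to some $x\in\R/\Z$. For fixed $j$ and large $m$, the point $f^j(z_m)$ avoids the sectors. So $f^j(z_m)\to F^j(x)$.

For large $j$, the length of the gap at $F^{j+1}(x)$ is $d$ times the length of the gap at $F^j(x)$, modulo $1$. These lengths are summable, so they eventually vanish. For such a $j$, the pieces $f^j(P_m)$ lie in arbitrarily narrow wedges. By Corollary \ref{cor:wedge}, $f^j(E)\subset A$. Thus, for every choice of $b$, all points of $E$ are eventually mapped into $H$. The same follows for each end that meets $A^*$ outside the cycle of $b$.

We now choose a second periodic point, whose ends are trivial. Take a Jordan domain $Y_0\supset A$ that contains no critical value, attracting point or parabolic point outside $A$. Let the last claim of Corollary \ref{cor:wedge} hold for $Y_0$ when $j\ge j_1$. Take a Jordan domain $Y$ with $A\subset Y\subset Y_0$ that avoids the first $j_1$ images of the critical values, except those in $A$. Repeat the construction of $b$, with $k$ so large that the same claim holds for $Y$ and $B_k$. We keep the old notation for the new puzzle.

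For $0\le j\le k$, let $E_j$ be the filled union of the ends containing $b_j$. By the first part, these ends avoid $H$. As $\partial H\subset J_f$, the continuum $E_j$ avoids $H$ too. Also $f$ maps $E_j$ into $E_{j-1}$, with indices modulo $k+1$, and maps the union of ends at $b_j$ onto that at $b_{j-1}$. So no $E_j$ meets $A$.

Each $E_j$ is joined to $B_j$ by the continuum $G_c^j(Q^\infty)$. So $E_j\subset Y_0$ for $j\ge j_1$, and $E_k\subset Y$. By the choice of these domains, no $E_j$ contains a critical value. Hence $f^{k+1}$ is univalent near $E_k$ and maps $E_k$ onto itself.

Suppose that $E_k$ is not a point. Uniformizing its complement, we get an analytic circle diffeomorphism, no iterate of which is the identity. It has a periodic point, given by the ray $R_k$. So it has a periodic point that attracts on at least one side. This point attracts an open set off the circle. Thus an open set outside $E_k$ converges to $E_k$ under $f^{k+1}$, and $E_k$ contains an attracting or parabolic point. This contradicts the choice of $Y_0$. So $E_j=\{b_j\}$ for all $j$.
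\end{proof}

Let $X$ be the filled union of $A^*$ and the ends that meet it. All its points outside the cycle of $b$ are eventually mapped into $H$. So Proposition \ref{prop:local} applies to $X$, and we fix the neighborhood $Y$ that it provides.

\begin{lem}\label{lem:graph}
For fixed $m$, distinct Fatou components in $f^{-m}(A^*)$ have diameters tending to zero, and they accumulate only at preimages of $b$.
\end{lem}
\begin{proof}
It suffices to take $m=0$. The orbits of these components stay in $X$, and enter $H$ through finitely many components. So Proposition \ref{prop:local} gives the first claim. Outside any neighborhood of the cycle of $b$, the sets $A_{k_0+1},\beta_0,\dots,\beta_k$ lie in a fixed preimage $f^{-i}(H)$. A small component away from the cycle is contained in these sets or has its boundary in them. So it lies in $f^{-i}(H)$, which contains only finitely many components.
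\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

We argue by induction on the number of irrationally neutral periodic points. If there are none, the statement is \cite[Theorem 1.2]{Ze}.

By \cite[Theorem 1.1]{Ze}, only finitely many components of $K_f$ have diameter greater than $\eps$. Each of them is eventually periodic \cite{KS,QY}, and a periodic one is the filled Julia set of a polynomial-like restriction of an iterate. Straightening \cite{DH} does not increase the number of neutral points. Also, a fixed iterate pulls small connected sets back to small sets. So we may assume that $J_f$ is connected and, passing to an iterate, that $0$ is an irrationally neutral fixed point. We use the puzzle of Theorem \ref{th:puzzle}.

Suppose that $V_j$ are distinct bounded Fatou components whose closures converge to a non-degenerate continuum $K\subset J_f$. We may assume that all of them land on one periodic component $U$. By Lemma \ref{lem:graph} and a diagonal argument, there is a nest of pieces $(P_m)$ such that $V_j\subset P_m$ for $j\ge m$. Thus $K\subset\bigcap\ol{P_m}$. By the \emph{orbit of the nest} we mean the nests $(f^t(P_{m+t}))_m$, $t\ge0$.

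If $U\subset H$, put $K_U=\emptyset$. Otherwise, let $K_U$ be the union of the ends containing the components in the cycle of $U$. By Theorem \ref{th:puzzle}, $K_U$ avoids $A^*$, and hence the boundaries of all pieces. So each of these ends has compactly nested pieces, and is the connected filled Julia set of a polynomial-like restriction of an iterate. Since $0\notin K_U$, the induction hypothesis shows that the Fatou components in $K_U$ shrink.

Put $Z=A^*\cup K_U$, and let $\mc N_m$ be the family of pieces of depth $m$ whose closures meet $Z$. By Theorem \ref{th:puzzle}, we can fix a depth $p$ with the following properties.

(i) Every critical point in a piece of $\mc N_p$ lies in $K_U$.

(ii) The closed pieces of depth $p-1$ that meet $A^*$ lie in $Y$, and are disjoint from those that meet $K_U$.

Let $M$ consist of the points of $K_f$ that lie in a closed piece of depth $p$ not in $\mc N_p$, or that lie in a closed piece of depth $p-1$ around $K_U$ but in no piece of depth $p$ around $K_U$. This set is compact and avoids $Z$. So do its filled components, since $\partial Z\subset J_f$. Hence there are finitely many pairs of Jordan domains $O'\Subset O$ such that each component of $M$ lies in some $O'$, and each $O$ lies in a piece of depth $0$ and avoids $Z$. By (i),
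\begin{equation}\label{eq:nocrit}
\text{a pullback of $O$ inside a piece of $\mc N_p$ contains no critical point.}
\end{equation}
There are three cases.

\medskip
\emph{Case 1. The orbit of the nest eventually stays in $\mc N_p$.} After applying an iterate, we may assume that it always does. If $V_j$ stays forever in the pieces of $\mc N_p$, then $V_j\subset K_U$. This can happen only for finitely many $j$. So $V_j$ leaves these pieces for the first time at a moment $t_j\to\infty$.

If $f^{t_j}(V_j)\subset M$, then by \eqref{eq:nocrit} some $O$ pulls back to $V_j$ with degree at most $d^p$. By Lemma \ref{lem:shrink}, this too can happen only finitely often.

Otherwise the orbit of $V_j$ stays in $Y$ up to time $t_j$, and $f^{t_j}(V_j)\subset f^{-p}(A^*)\sm H$. By Lemma \ref{lem:graph}, along a subsequence these components are all equal or shrink to a point of $\Omega$. Proposition \ref{prop:local} gives a contradiction.

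\medskip
\emph{Case 2. The orbit of the nest enters every $\mc N_m$, and leaves $\mc N_p$ infinitely often.} Let $t_1$ be its first entry time into $\mc N_m$. The pieces $f^t(P_{m+t_1})$, $t<t_1$, are pairwise disjoint. So $f^{t_1}$ has degree at most $d^{d-1}$ on $P_{m+t_1}$.

Let $t_2\ge t_1+m$ be the first time in this range at which the orbit is outside $\mc N_p$. Then $f^{t_2}(K)$ lies in some $O'$. The orbit is in $\mc N_p$ during $[t_1,t_1+m-p]$ and during $[t_1+m,t_2)$. By \eqref{eq:nocrit}, $O$ pulls back to time $t_1$ with degree at most $d^{2p}$. Since $t_2-t_1\ge m$, this pullback lies in $f^{t_1}(P_{m+t_1})$. So $O$ pulls back to $K$ with bounded degree. As $m$ is arbitrary, Lemma \ref{lem:shrink} shows that $K$ is a point, a contradiction.

\medskip
\emph{Case 3. The orbit of the nest never enters some $\mc N_m$.} Let $W$ be the union of the other pieces of depth $m\ge1$, and let $K_W$ be the set of points whose orbits stay in $W$. Since $\ol W$ avoids $A^*$, an orbit that stays in $\ol W$ never meets $\partial W$. So $K_W$ is compact. The compact set
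$$M'=(K_f\cap\ol W)\sm f^{-1}(W)$$
avoids $K_W\cup\Gamma$. As before, we cover its components by finitely many pairs $O'\Subset O$, with $O$ inside a piece of depth $0$ and disjoint from $K_W$.

The component $V_j$ leaves $W$ for the first time at a moment $t_j+1\to\infty$. So $f^{t_j}(V_j)$ lies in some $O'$. For $t\ge m$, the $t$-th pullback of $O$ along this orbit lies in $W$ and avoids $K_W$. A critical point in it stays in $W$ for $t-m$ steps but is not in $K_W$. This bounds $t$. So $O$ pulls back to $V_j$ with bounded degree, which contradicts Lemma \ref{lem:shrink}.

\medskip
All three cases are impossible, and Theorem \ref{th:main} follows.\qed

\end{document}
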